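\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\A}{\bm{A}}
\newcommand{\OO}{\bm{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the Optimality of Accelerated First-Order Methods\\ among All Algorithms with Limited Memory}
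\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Accelerated first-order methods solve regularized empirical risk minimization with $n$ samples after reading about $\sqrt{n/\epsilon}$ data points, and problems with $n$ linear constraints after reading about $n/\sqrt{\epsilon}$ constraints. These rates are called optimal because of oracle lower bounds, which do not apply to an algorithm that sees the data. We prove matching lower bounds for explicitly given data, with no oracle, no span condition and no hardness assumption. Every algorithm that scans the data repeatedly with $n^{2-\delta}$ bits of memory must read $\Omega(\sqrt{n/\epsilon})$ points to solve SVM or least absolute deviation in dimension $n$, and $\Omega(n/\sqrt{\epsilon})$ constraints in the constrained case. For least squares in dimension $d$ with condition number $\kappa$, an algorithm with $d^{2-\delta}$ bits needs $\Omega(\sqrt{\kappa}\log\frac1\epsilon)$ passes, as many as the Chebyshev iteration. When uniform random sampling is also allowed and the memory is a small power of $n$, we prove the lower bound $\Omega(\sqrt{n/\mu}\log\frac1\epsilon)$ for smooth losses with regularization $\mu$, which is the rate of accelerated variance reduction. All bounds hold up to a polynomial number of passes. As a by-product, linear programming needs $\Omega((d/\log d)^{1/3})$ passes with any fixed polynomial amount of memory.
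\end{abstract}

\section{Introduction}

This paper asks how much data must be read to solve the regularized empirical risk minimization (ERM) problem with linear predictors,
\begin{equation}\label{erm}
\min_{\x\in\R^d}\ F(\x)\equiv\frac{\mu}{2}\|\x\|^2+\frac1n\sum_{i=1}^n\phi_i(\A_i^T\x),
\end{equation}
or its constrained counterpart,
\begin{equation}\label{con}
\min_{\x\in\R^d}\ F(\x)\equiv\frac{\mu}{2}\|\x\|^2,\qquad s.t.\quad \A_i^T\x=b_i\ \ (\mbox{or }\A_i^T\x\geq b_i),\quad i=1,\cdots,n.
\end{equation}
Here $\|\A_i\|\leq1$. The loss $\phi_i(y)$ is $\frac12(y-b_i)^2$ for ridge regression, $|y-b_i|$ for least absolute deviation (LAD), $\max\{0,1-y\}$ for SVM, and $\frac12\max\{0,b_i-y\}^2$ for the squared hinge loss with margin $b_i$. We call $(\A_i,b_i)$ a \emph{record}, and we count $n$ reads of records as one \emph{pass}.

Accelerated methods reach an $\epsilon$-optimal solution with few reads. For smooth losses they need $O((n+\sqrt{n/\mu})\log\frac1\epsilon)$ reads \cite{apcg,katyusha}. Li and Lin \cite{lilin} analyzed the primal solutions of the accelerated randomized dual coordinate ascent (ARDCA). They obtained $O(n\log n+\sqrt{n/\epsilon})$ reads for Lipschitz losses and $O(n/\sqrt\epsilon)$ reads for constraints.

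These rates are regarded as optimal because of the lower bounds in \cite{nesterov,ws,lan}. However, the hard functions in those bounds are hidden behind an oracle that reveals them a little at a time. A record of (\ref{erm}) is completely known after one read, so an unrestricted algorithm needs only one pass. The distinction matters: for regression, algorithms that store and preprocess the data do beat the oracle rate \cite{agarwal,ds}. What first-order methods offer is small memory. The question is therefore whether some other algorithm with small memory can read much less.

One line of work answers this question by restricting the operations. The bounds of \cite{leesidford,as} assume that the iterates stay in certain linear spans. Those of \cite{bhsw,dem} count matrix-vector products, and \cite{dem} obtains the tight bound $\Omega(\sqrt\kappa\log\frac1\epsilon)$. Rounds of linear measurements are studied in \cite{kw}, and a subgradient oracle with limited memory in \cite{mssv}. None of these models lets the algorithm compute an arbitrary function of what it reads.

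Another line of work restricts only the memory. One-pass algorithms for regression and linear separation need $\Omega(d^2)$ bits \cite{cw,dks}, and \cite{as} has a similar bound for one round of communication. With subquadratic memory, regression from fresh Gaussian samples needs $\Omega(d\log\log\frac1\epsilon)$ samples \cite{ssv}. Nearly quadratic memory bounds are known for $o(\sqrt{\log d})$ passes for reachability and related problems \cite{ckpssy}, and for polynomially many passes for minimum cuts with exponentially large weights \cite{ack}. The pass bounds of \cite{chanchen,akz} for linear programming concern constant dimension. As far as we know, no bound for unrestricted computation has reached the rates of first-order methods for (\ref{erm}) or (\ref{con}).

\subsection{Contributions}

For algorithms that scan the data, we prove that the accelerated rates cannot be improved unless the memory is nearly quadratic (Theorem \ref{thm1}). This covers ridge regression, LAD, SVM and equality constraints. The memory may hold all primal and dual variables, and polynomially many further vectors, such as a sketch or a quasi-Newton history. For least squares, the result identifies $\Theta(\sqrt\kappa\log\frac1\epsilon)$ as the number of passes with subquadratic memory (Corollary \ref{cor_ls}).

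For algorithms that may also sample records uniformly at random, we prove that the rate of accelerated variance reduction cannot be improved with small memory (Theorem \ref{thm2}). This holds even when $d$ is far smaller than $n$. The same construction gives a polynomial lower bound on the number of passes for linear programming (Corollary \ref{cor_lp}).

The results have limits. The records are stored in a worst-case order, and access to a record of the algorithm's choice is not covered. Neither is random sampling combined with $n$ or more bits of memory. Thus we match the \emph{rates} of ARDCA, but ARDCA itself lies outside both models. The matching algorithms within the models are accelerated full gradient methods and Katyusha \cite{katyusha}.

\subsection{Assumption, Notation and Problem Formulation}

\subsubsection{Assumption}

\begin{assumption}\label{model}
The algorithm has a state of $S\geq1$ bits and makes $Pn$ reads, where $P$ is a positive integer.
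\begin{enumerate}
\item A read is a \emph{scan}, which returns the next record in the cyclic order $1,\cdots,n,1,\cdots$, or a \emph{draw}, which returns an independent uniformly random record. The record is returned exactly, together with its index.
\item The type of the next read is an arbitrary measurable function of the state, the step number and a random seed. The next state is an arbitrary measurable function of these and the record just read. The seed is not charged to the memory.
\item The output $\hat\x$ is a measurable function of the final state and the seed.
\end{enumerate}
\end{assumption}

\subsubsection{Notation}

Bold letters denote vectors and matrices, $\|\cdot\|$ is the Euclidean norm, and $\A$ is the matrix with columns $\A_i$. We write $(s)_+=\max\{0,s\}$, and $t\equiv r$ when $t$ and $r$ have the same parity. Logarithms are natural. We use $\TV$, $\KL$ and $I(\cdot\,;\cdot)$ for total variation distance, relative entropy and mutual information. $W_2$ is the quadratic Wasserstein distance, with the Euclidean norm on vectors and the Frobenius norm on matrices.

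\subsubsection{Problem Formulation}

Let $\x^*$ be the optimal solution. For the two Lipschitz losses, $\x$ is \emph{$\epsilon$-optimal} if $F(\x)\leq F(\x^*)+\epsilon$. For the two smooth losses, whose scale is arbitrary, we require $F(\x)\leq(1+\epsilon)F(\x^*)$.

For problem (\ref{con}) we consider instances with an optimal multiplier $\uu^*$ of norm at most $U$. We require that $F(\x)\leq F(\x^*)+\epsilon$ and that the vector of constraint violations has norm at most $\epsilon/U$. The Lagrangian at $\uu^*$ is $\mu$-strongly convex and is minimized at $\x^*$, so such a point satisfies
\begin{equation}\label{lag}
\frac\mu2\|\x-\x^*\|^2\leq2\epsilon.
\end{equation}
An algorithm \emph{fails} on a class of problems if, on some instance of the class, its output is $\epsilon$-optimal with probability at most $1/3$. By averaging, it suffices to prove this for a random instance.

All our random instances have the same form. The variable contains blocks $\x_1,\cdots,\x_T\in\R^k$, called \emph{layers}, where $T$ is a multiple of 4. The solution is $\x_t^*=c_t\vv_t$, with fixed numbers $c_1\geq\cdots\geq c_T>0$ and random unit vectors $\vv_t$. The records of layer $t$ link $\x_{t-1}$ to $\x_t$. Those of the even layers are stored in the first half of the data, and those of the odd layers in the second half. Other positions hold fixed records, which are zero unless specified. Unused coordinates vanish at $\x^*$ and can only increase the error, so we ignore them.

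\begin{lemma}\label{layers}
Suppose that $\PP(\|\hat\x_t/c_t-\vv_t\|\leq1/2)\leq1/6$ for every $T/2<t\leq T$. Then, with probability at least $2/3$,
\begin{equation}\label{far}
\sum_{t=1}^T\|\hat\x_t-\x_t^*\|^2\geq\frac{Tc_T^2}{16}.
\end{equation}
\end{lemma}
\begin{proof}
The expected number of these $T/2$ events that occur is at most $T/12$. By Markov's inequality, fewer than $T/4$ occur with probability at least $2/3$. Each of the others contributes at least $c_T^2/4$.
\end{proof}

\section{Lower Bounds for Algorithms That Scan the Data}

Our main result is the following.

\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ with the following property. Let $d\geq n$, $\mu>0$, $U>0$ and $0<\epsilon\leq10^{-4}$. An algorithm that satisfies Assumption \ref{model} and makes only scans fails whenever
\begin{equation}\label{range1}
P\leq c\min\left\{P^*,\ (n^2/S)^{1/4}\right\},
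\end{equation}
where
\begin{enumerate}
\item $P^*=\frac{1}{\sqrt{n\mu}}\log\frac1\epsilon$ for ridge regression;
\item $P^*=\frac{U}{\sqrt{\mu\epsilon}}$ for problem (\ref{con}) with equality constraints;
\item $P^*=\frac{1}{\sqrt{n\mu\epsilon}}$ for LAD, and also for SVM provided that $\mu\leq c$ and $\epsilon\leq cn\mu$.
\end{enumerate}
\end{theorem}

Thus $\Omega(nP^*)$ reads are necessary when $S\leq n^{2-\delta}$ and $1/c\leq P^*\leq n^{\delta/4}$. For comparison, we recall the bound for ARDCA.

\begin{proposition}[\cite{lilin}]
For LAD and SVM with $\epsilon=O(\frac1{n\mu})$, ARDCA finds a point with $\E F(\hat\x)-F(\x^*)\leq\epsilon$ in $O\big(n\log(2+n\mu F(\0))+\sqrt{n/(\mu\epsilon)}\big)$ iterations.
\end{proposition}

The leading term is $nP^*$. Moreover, our instances for ridge regression, LAD and equality constraints satisfy $\|\A\|_2\leq2$. On all such data, accelerated full gradient methods in the primal or the dual \cite{nesterov,smooth} need $O(1+P^*)$ passes, where $n\mu\leq1$ is assumed for ridge regression. They use only scans and store $O(n+d)$ numbers. Here and below, upper bounds are quoted in exact arithmetic.

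\begin{remark}
The proof uses the state only at the ends of the two halves of the data. Theorem \ref{thm1} therefore remains true if the algorithm has unlimited memory and random access within the half that it is reading. This includes out-of-core methods that solve a subproblem exactly on each half.
\end{remark}

\section{Analysis of the Lower Bounds}

Section \ref{intuition} explains the idea on the simplest instance. Section \ref{general} proves Theorem \ref{thm1}.

\subsection{Intuition: A Case Study}\label{intuition}

Consider the equations $\x_t=\OO_t\x_{t-1}$, where $\x_0$ is known and the $\OO_t$ are rotations of $\R^k$. This is Nesterov's chain \cite{nesterov}, split by parity as in \cite{as}. A gradient method advances a constant number of layers in each pass. If the $\OO_t$ were permutation matrices, an algorithm with nearly linear memory could store them all. We therefore take uniformly random rotations. Communication problems about a rotated vector appear in \cite{raz,kr}.

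Following the chain resembles pointer chasing, and we use the round-by-round scheme of Nisan and Wigderson \cite{nw}. That scheme keeps the next pointer nearly uniform in total variation, which is impossible here. An algorithm can store $\ell$ rows of $\OO_t$ and then predict $\ell$ coordinates of $\OO_t\vv$ for every $\vv$. However, those coordinates typically carry only a fraction $\ell/k$ of the squared norm. This suggests measuring the distance from uniformity by $W_2$. Since rotations are isometries, the errors from successive layers then add and are never amplified.

\subsection{The General Problem}\label{general}

\subsubsection{A Chain of Rotations}

Let $k\geq3$, and let $\OO_1,\cdots,\OO_T$ be independent with the Haar distribution $\mathsf h$ on $SO(k)$. Put $\vv_0=(1,\cdots,1)^T/\sqrt k$ and $\vv_t=\OO_t\vv_{t-1}$. We use Talagrand's inequality on $SO(k)$: every probability measure $\beta$ satisfies
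\begin{equation}\label{talagrand}
W_2^2(\beta,\mathsf h)\leq\frac{8}{k-2}\KL(\beta\|\mathsf h).
\end{equation}
Indeed, the metric induced by the Frobenius norm has Ricci curvature $(k-2)/4$ \cite{meckes}. The Bakry--\'Emery criterion and the Otto--Villani theorem \cite{ov} give (\ref{talagrand}) for the geodesic distance, which dominates the Frobenius distance.

\begin{lemma}\label{rotations}
Let $M=(M_1,\cdots,M_R)$, where $M_r\in\{0,1\}^S$ is a function of $M_1,\cdots,M_{r-1}$ and $\{\OO_t:t\not\equiv r\}$. Then for every $R\leq t\leq T$ and every function $\y$ of $M$,
\[
\PP\left(\|\y-\vv_t\|\leq\tfrac12\right)\leq\frac3k+\frac{272\,TRS}{k^2}.
\]
\end{lemma}
\begin{proof}
Let $M_r$ be empty for $r>R$, and let $\mathsf u$ be the uniform distribution on the unit sphere. Let $\F_t$ be generated by $M_1,\cdots,M_t$ and $\OO_1,\cdots,\OO_{t-1}$. Denote by $\nu_t$ the law of $\vv_t$ given $\F_t$, and put
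\[
\Delta_t=\left(\E\,W_2^2(\nu_t,\mathsf u)\right)^{1/2}.
\]
Since $M_1$ is independent of $\OO_1$, we have $\Delta_1=0$.

The set of inputs that produce given messages $M_1,\cdots,M_t$ is the product of a set of odd matrices and a set of even matrices. Hence the odd and even families are independent given these messages, and also given $\F_t$. Let $\beta$ be the law of $\OO_{t+1}$ given $\F_t$. We obtain $\F_{t+1}$ from $\F_t$ by adding $\OO_t$ and $M_{t+1}$. Both are determined by $\F_t$ and the family that does not contain $\OO_{t+1}$. So $\OO_{t+1}$ still has law $\beta$ given $\F_{t+1}$, while $\vv_t$ is now known.

Write $\beta\vv$ for the law of $\OO\vv$ when $\OO\sim\beta$, and put $g(\vv)=W_2(\beta\vv,\mathsf u)$. We have shown that $\nu_{t+1}=\beta\vv_t$, so
\[
\Delta_{t+1}^2=\E\int g^2\,d\nu_t.
\]
Using the same $\OO$ for two vectors shows that $g$ is 1-Lipschitz. Consequently,
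\begin{equation}\label{step1}
\|g\|_{L^2(\nu_t)}\leq W_2(\nu_t,\mathsf u)+\|g\|_{L^2(\mathsf u)}.
\end{equation}
Let $(\OO,\OO')$ be an optimal coupling of $\beta$ and $\mathsf h$. For every unit vector $\w$, the vector $\OO'\w$ has law $\mathsf u$. Therefore
\begin{equation}\label{step2}
\|g\|_{L^2(\mathsf u)}^2\leq\int\E_{\OO,\OO'}\|(\OO-\OO')\w\|^2\,d\mathsf u(\w)=\frac{W_2^2(\beta,\mathsf h)}{k}\overset{a}\leq\frac{24}{k^2}\KL(\beta\|\mathsf h),
\end{equation}
where $\overset{a}\leq$ uses (\ref{talagrand}) and $k-2\geq k/3$.

Define $I_{t+1}=I(\OO_{t+1};M\mid\OO_1,\cdots,\OO_t)$. The matrices are independent, so
\[
\E\,\KL(\beta\|\mathsf h)=I(\OO_{t+1};\F_t)\leq I(\OO_{t+1};M,\OO_1,\cdots,\OO_t)=I_{t+1}.
\]
By (\ref{step1}), (\ref{step2}) and Minkowski's inequality, $\Delta_{t+1}\leq\Delta_t+\sqrt{24I_{t+1}}/k$. The chain rule gives $\sum_tI_t\leq RS\log2$. By the Cauchy--Schwarz inequality,
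\[
\Delta_t^2\leq17\,TRS/k^2\qquad\mbox{for all }t\leq T.
\]

Finally, let $t\geq R$, so that $\y$ is $\F_t$-measurable. Given $\F_t$, couple $\vv_t$ optimally with $\w\sim\mathsf u$. If $\|\y-\vv_t\|\leq1/2$, then $\|\vv_t-\w\|\geq1/4$ or $\|\y-\w\|\leq3/4$. The first event has probability at most $16\Delta_t^2$. The second implies $\y\neq\0$ and $\ip{\w}{\y/\|\y\|}^2\geq7/16$, which has probability at most $16/(7k)$.
\end{proof}

\subsubsection{The Hard Instances}\label{instances}

Assume (\ref{range1}) with $c$ sufficiently small. Set
\[
T=4P,\qquad k=\left\lfloor\frac{n}{32T}\right\rfloor\geq\frac{n}{64T},\qquad \rr_t(\x)=\OO_t^T\x_t-\x_{t-1},
\]
where $\x_0=\rho\vv_0$ is a constant. Each coordinate of $\rr_t$ is an affine function of $\x$. It depends on no rotation other than $\OO_t$, and its gradient has norm at most $\sqrt2$.

\paragraph{Ridge regression.}
Let $\rho=1$, $\theta=\frac1{4T}\log\frac1\epsilon$, $\lambda=2\cosh\theta-2\geq\theta^2$ and $a=\sqrt{n\mu/\lambda}$. Since $P\leq cP^*$, we have $a^2\leq1/2$. Take the coordinates of $a\rr_t$ as the residuals $\A_i^T\x-b_i$ of layer $t$. Then $F=\frac{a^2}{2n}G$, where
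\[
G(\x)=\lambda\|\x\|^2+\sum_{t=1}^T\|\rr_t(\x)\|^2.
\]
The point $\x_t=c_t\vv_t$ is stationary when $(2+\lambda)c_t=c_{t-1}+c_{t+1}$ for $1\leq t\leq T$, with $c_0=1$ and $c_{T+1}=c_T$. The solution is
\[
c_t=\frac{\cosh(\theta(T+\frac12-t))}{\cosh(\theta(T+\frac12))}\in[e^{-\theta t},1].
\]
Summation by parts gives $G(\x^*)=1-c_1\leq\theta$. We also have $c_T^2\geq\sqrt\epsilon$ and $\theta T\geq1$. Hence (\ref{far}) implies
\begin{equation}\label{ridgegap}
G(\hat\x)-G(\x^*)\geq\frac{\lambda T\sqrt\epsilon}{16}\geq\frac{\theta\sqrt\epsilon}{16}>\epsilon G(\x^*),\qquad
\|\hat\x-\x^*\|^2\geq\frac{\sqrt\epsilon}{16}\|\x^*\|^2.
\end{equation}

\paragraph{Equality constraints.}
For this and the next two instances, let $\rho^2=128\epsilon/(\mu T)$ and $\x_t^*=\rho\vv_t$. Then (\ref{far}) implies
\begin{equation}\label{fourEps}
\frac\mu2\|\hat\x-\x^*\|^2\geq4\epsilon.
\end{equation}
Since $\ip{\vv_t}{\x_t}-\rho=\sum_{s\leq t}\ip{\vv_{s-1}}{\rr_s(\x)}$, we have the identity
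\begin{equation}\label{identity}
\frac\mu2\|\x\|^2-\frac\mu2\|\x^*\|^2=\frac\mu2\|\x-\x^*\|^2+\mu\rho\sum_{t=1}^T(T-t+1)\ip{\vv_{t-1}}{\rr_t(\x)}.
\end{equation}
Impose the constraints $\rr_t(\x)/\sqrt2=\0$. By (\ref{identity}), $\x^*$ is optimal, with multipliers $\uu_t^*=-\sqrt2\mu\rho(T-t+1)\vv_{t-1}$. They satisfy $\|\uu^*\|\leq16T\sqrt{\mu\epsilon}\leq U$.

\paragraph{LAD.}
Kashin's theorem \cite{kashin} gives an absolute constant $c_K\in(0,1]$ and, for every $k$, an orthogonal matrix $\bm Q$ such that $\|\y\|_1+\|\bm Q\y\|_1\geq c_K\sqrt k\|\y\|$ for all $\y\in\R^k$. Take as residuals the coordinates of $\rr_t/\sqrt2$ for $t\geq1$ and those of $\bm Q\rr_t/\sqrt2$ for $t\geq2$. For $t=1$ we have $\|\rr_1\|_1\geq\sqrt k|\ip{\vv_0}{\rr_1}|$ directly. Thus
\[
\frac1{2n}\sum_i|\A_i^T\x-b_i|\geq\frac{c_K\sqrt k}{2\sqrt2\,n}\sum_t|\ip{\vv_{t-1}}{\rr_t(\x)}|\overset{b}\geq\mu\rho T\sum_t|\ip{\vv_{t-1}}{\rr_t(\x)}|,
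\]
where $\overset{b}\geq$ holds because $k\geq n/(64T)$ and $T\leq c_K/(256\sqrt{n\mu\epsilon})$. Adding (\ref{identity}) gives
\begin{equation}\label{penalty}
\frac\mu2\|\x\|^2+\frac1{2n}\sum_i|\A_i^T\x-b_i|\geq\frac\mu2\|\x^*\|^2+\frac\mu2\|\x-\x^*\|^2.
\end{equation}
All residuals vanish at $\x^*$. So $\x^*$ is optimal and $F(\x)-F(\x^*)\geq\frac\mu2\|\x-\x^*\|^2$.

\paragraph{SVM.}
An absolute value can be written with two hinges and one extra coordinate $z$. The following lemma is proved in Appendix A.

\begin{lemma}\label{svm}
If $\mu\leq c$ and $\epsilon\leq cn\mu$, there is an SVM instance with $n$ records and solution $(\x^*,2)$ such that $F(\x,z)-F(\x^*,2)\geq\frac\mu2\|\x-\x^*\|^2$. Layer $t$ has at most $4k$ records, which depend only on $\OO_t$. The other records are fixed.
\end{lemma}

\subsubsection{Proof of Theorem \ref{thm1}}

Fix the seed. Let $M_r$ be the state after the $r$-th half pass, for $r\leq R=2P=T/2$. The first half of the data holds the even layers, so these messages satisfy the hypothesis of Lemma \ref{rotations}. By (\ref{range1}),
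\[
\frac1k\leq\frac{256P}{n}\leq256c,\qquad\frac{TRS}{k^2}\leq\frac{2^{19}P^4S}{n^2}\leq2^{19}c^4.
\]
For small $c$, Lemma \ref{rotations} with $\y=\hat\x_t/c_t$ gives the hypothesis of Lemma \ref{layers}. Hence (\ref{far}) holds with probability at least $2/3$. On this event $\hat\x$ is not $\epsilon$-optimal. For ridge regression this is (\ref{ridgegap}). For equality constraints, (\ref{fourEps}) contradicts (\ref{lag}). For LAD and SVM, (\ref{fourEps}) shows that the objective gap is at least $4\epsilon$.\hfill$\Box$

\section{Extension to Algorithms with Random Sampling}

Variance-reduced methods interleave scans and draws. We now allow both, in any adaptive pattern.

\begin{theorem}\label{thm2}
There is an absolute constant $c>0$ with the following property. Let $n\geq2$, $\mu>0$, $U>0$ and $0<\epsilon\leq10^{-4}$. An algorithm that satisfies Assumption \ref{model} fails whenever
\begin{equation}\label{range2}
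P\leq c\min\left\{P^*,\ \left(\frac{d}{\log n}\right)^{1/3},\ \left(\frac{n}{(S+\log n)^3}\right)^{1/29}\right\},
\end{equation}
where
\begin{enumerate}
\item $P^*=\frac1{\sqrt{n\mu}}\log\frac1\epsilon$ for the squared hinge loss, provided that $n\mu\leq1/16$;
\item $P^*=\frac{U}{\sqrt{\mu\epsilon}}$ for problem (\ref{con}) with inequality constraints.
\end{enumerate}
\end{theorem}

We have not optimized the exponent $1/29$. When $P^*$ is the smallest term, the first case requires $\Omega(\sqrt{n/\mu}\log\frac1\epsilon)$ reads. The second requires $\Omega(nU/\sqrt{\mu\epsilon})$ reads, which is the $n/\sqrt\epsilon$ rate of \cite{lilin}. The first bound is attained within the model.

\begin{proposition}[\cite{katyusha}]
If every $\phi_i$ is convex and 1-smooth, Katyusha reduces the expected objective gap of (\ref{erm}) by a factor $\epsilon'\leq1/2$ with $O((n+\sqrt{n/\mu})\log\frac1{\epsilon'})$ scans and draws. It stores $O(d)$ numbers.
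\end{proposition}

For nonnegative losses, $F(\0)-F(\x^*)\leq(1+1/\mu)F(\x^*)$. So the two bounds agree up to a constant factor when $\epsilon\leq\mu$, and up to a logarithm otherwise.

The difficulty in the proof is that draws connect the two halves of the data, which destroys the conditional independence used in Lemma \ref{rotations}. We recover it on a small random part of the instance, by showing that the algorithm cannot notice when that part is never drawn. That small memory makes an algorithm insensitive to typical randomly queried inputs is the theme of \cite{rz,dinur}. Here it has to be combined with scans, which can be sensitive to every record.

\subsection{Analysis of a Chain of Permutations}

Let $\pi_1,\cdots,\pi_T$ be independent uniform permutations of $\{1,\cdots,N\}$. The records of layer $t$ are the triples $(t,j,\pi_t(j))$. They form $N$ disjoint paths through the layers. The \emph{true path} is given by $j_0=1$ and $j_t=\pi_t(j_{t-1})$.

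Consider a game with $R\leq T$ stages. Each stage produces $J\leq T^2$ messages of $S$ bits. A message of stage $r$ is a randomized function of
\begin{itemize}
\item all earlier messages;
\item the permutations $\pi_t$ with $t<r$ or $t\not\equiv r$;
\item a fresh \emph{batch}, which contains an independent Poisson number of copies of each record, with mean $\tau=1/(2T)$, except that the true records of layers $1,\cdots,r$ are left out.
\end{itemize}

\begin{lemma}\label{game}
There is an absolute constant $C$ such that, if $N\geq CT^{28}S^3$, then for every $R<t\leq T$ no function of the messages equals $j_t$ with probability above $1/12$.
\end{lemma}
\begin{proof}
Let $H=RJ\leq T^3$ be the number of messages. Let $m=C_1T^{11}S$ for a large integer constant $C_1$, and put
\[
\delta=\sqrt{2S/N},\qquad\eta=T\sqrt{HS/m}.
\]
We may assume $m\leq N/2$. To \emph{suppress} a record means to leave it out of the batches. The player's access to the permutations is not affected. Let $\C$ consist of the true path and $m-1$ other paths chosen uniformly at random. We compare three experiments:
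\begin{itemize}
\item $\PP_0$ is the game itself;
\item $\PP_1$ also suppresses the $m-1$ other paths of $\C$;
\item $\PP_2$ suppresses all of $\C$.
\end{itemize}
The \emph{kernel} of a message is its law given the permutations, the chosen paths and the earlier messages. By coupling two experiments until their first disagreement, we see that their total variation distance is at most the sum over messages of the expected distance between their kernels. These expectations may be taken under either experiment.

\emph{Step 1: suppressing a random path.} Fix the permutations, the suppressed records and the earlier messages. For every path $w$ that has no suppressed record, fix a subset of its records, and let $\xi_w$ be the vector of their counts in the next batch. The $\xi_w$ are independent, and $\PP(\xi_w=0)\geq e^{-\tau T}>1/2$. Let $M'$ be the next message, with law $K$, and let $K_w$ be its law given $\xi_w=0$. This is its law when that subset is suppressed. Independence and Pinsker's inequality give
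\[
S\geq\sum_wI(\xi_w;M')\geq\frac12\sum_w\KL(K_w\|K)\geq\sum_w\TV(K_w,K)^2.
\]
If $w$ is uniform among at least $N/2$ such paths, then
\begin{equation}\label{delete}
\E_w\TV(K_w,K)\leq\delta.
\end{equation}
So suppressing one more random path in all batches changes an experiment by at most $H\delta$. In particular, $\TV(\PP_0,\PP_1)\leq mH\delta$.

\emph{Step 2: the true path is hidden under $\PP_2$.} Let $Z$ be the set of records outside $\C$. It determines the set $L_t$ of the $m$ labels that $\C$ occupies at level $t$. Given $Z$, the restrictions $\sigma_t:L_{t-1}\to L_t$ of the $\pi_t$ are independent uniform bijections, and the batches do not depend on them.

Let $\G_t$ be generated by $Z$, the messages of stages up to $\min\{t,R\}$, and all $\sigma_s$ with $s\neq t$. Let $\eta_t$ be the expected total variation distance between the law of $j_t$ given $\G_t$ and the uniform law on $L_t$. We claim that
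\begin{equation}\label{hidden}
\eta_t\leq\eta\qquad\mbox{for all }t\leq T.
\end{equation}
Clearly $\eta_1=0$. Let $\mathcal H$ be defined like $\G_t$, but without $\sigma_{t+1}$. Each message in $\mathcal H$ depends on at most one of $\sigma_t$ and $\sigma_{t+1}$. So the likelihood factorizes, and these two bijections are independent given $\mathcal H$. Let $\beta$ be the law of $\sigma_{t+1}$ given $\mathcal H$, and let $\beta_j$ be the corresponding law of $\sigma_{t+1}(j)$. The messages of stage $t+1$ do not use $\sigma_{t+1}$, so $\beta$ is also its law given $\G_{t+1}$. Since $\mathcal H\subset\G_t$,
\[
\eta_{t+1}=\E\,\TV(\beta_{j_t},\mathrm{unif})\leq\eta_t+\E\,\frac1m\sum_{j\in L_t}\TV(\beta_j,\mathrm{unif}).
\]

The inequality of Carlen, Lieb and Loss \cite{cll} states that a uniform bijection $\sigma$ between $m$-element sets satisfies
\[
\E\prod_jf_j(\sigma(j))\leq\prod_j\Big(\frac1m\sum_lf_j(l)^2\Big)^{1/2}
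\]
for all nonnegative functions $f_j$. Take $f_j=\sqrt{m\beta_j}$. The variational formula for relative entropy then gives $\sum_j\KL(\beta_j\|\mathrm{unif})\leq2\KL(\beta\|\mathrm{unif})$. The messages have at most $HS$ bits, so $\E\,\KL(\beta\|\mathrm{unif})\leq HS$. Pinsker's inequality now yields $\eta_{t+1}\leq\eta_t+\sqrt{HS/m}$, which proves (\ref{hidden}).

For $t>R$, all messages belong to $\G_t$. Hence a guess of $j_t$ is correct under $\PP_2$ with probability at most $1/m+\eta$.

\emph{Step 3: $\PP_1$ is close to $\PP_2$.} Fix a message of stage $r$, and let $Q$ be its kernel under $\PP_2$. For $j\in L_r$, let $Q_j$ be the kernel obtained by restoring, in layers $r+1,\cdots,T$, the records of the path through $j$. The kernel under $\PP_1$ is $Q_{j_r}$.

The function $j\mapsto\TV(Q_j,Q)$ does not involve $\sigma_r$, so it is $\G_r$-measurable. Let $w$ be a uniformly random path of $\C$ other than the true one, and let $j(w)$ be its label in $L_r$. By (\ref{hidden}),
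\[
\E_{\PP_2}\TV(Q_{j_r},Q)\leq\eta+\frac1m+\E_{\PP_2}\TV(Q_{j(w)},Q).
\]
Let $\PP_3$ be the experiment that suppresses $\C\setminus\{w\}$. Under $\PP_3$, given the permutations, $\C\setminus\{w\}$ and the messages, $w$ is uniform among the $N-m+1$ unsuppressed paths. Step 1 gives $\TV(\PP_2,\PP_3)\leq H\delta$, for the joint laws that include $w$.

The kernel $Q$ arises from the kernel of $\PP_3$ by suppressing all of $w$. The kernel $Q_{j(w)}$ arises by suppressing its first $r$ records. Two applications of (\ref{delete}) give $\E_{\PP_3}\TV(Q_{j(w)},Q)\leq2\delta$. Summing over the messages,
\[
\TV(\PP_1,\PP_2)\leq H\Big(\eta+\frac1m+(H+2)\delta\Big).
\]

Combining the three steps and using $H+2\leq m$, a guess is correct under $\PP_0$ with probability at most
\[
2H\Big(\eta+\frac1m\Big)+2mH\delta\leq\frac4{\sqrt{C_1}}+2C_1\sqrt{\frac{2T^{28}S^3}{N}}.
\]
This is at most $1/12$ if $C_1$ and then $C$ are large enough.
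\end{proof}

The next lemma, proved in Appendix B, reduces algorithms to the game.

\begin{lemma}\label{simulation}
Let $R=500P$, $T=2R$, $J=8PT$, $n\geq2T^3$ and $N=\lfloor n/(2T)\rfloor$. Suppose that the record in position $(t,j)$ is a fixed function of $(t,j,\pi_t(j))$, and that all other records are fixed. Then every algorithm satisfying Assumption \ref{model} can be simulated in the game, with public coins and messages of $S+O(\log n)$ bits. The simulation reproduces the output except with probability $1/12$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm2}}

Use the parameters of Lemma \ref{simulation}, and put $\alpha=1/(4T)$ and $k=\lceil64T^2\log N\rceil$. By Hoeffding's inequality and a union bound, there are vectors $\e_1,\cdots,\e_N\in\{\pm1/\sqrt k\}^k$ with $|\ip{\e_j}{\e_l}|\leq\alpha$ for $j\neq l$. By (\ref{range2}), $Tk\leq d$. Let $\vv_t=\e_{j_t}$ and $\x_0=c_0\e_1$. To the record $(t,j,\pi_t(j))$ we attach the affine function
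\begin{equation}\label{link}
s_{t,j}(\x)=\ip{\e_j}{\x_{t-1}}-\ip{\e_{\pi_t(j)}}{\x_t}-\gamma_t.
\end{equation}
Chains with margins of this kind are used for oracle lower bounds in \cite{nemirovski,cjjs}. At the point $\x_t^*=c_t\vv_t$ we have
\begin{equation}\label{values}
s_{t,j_{t-1}}(\x^*)=c_{t-1}-c_t-\gamma_t,\qquad s_{t,j}(\x^*)\leq2\alpha c_{t-1}-\gamma_t\quad(j\neq j_{t-1}).
\end{equation}

Distinct vectors $\e_j$ are more than 1 apart. So if $\|\hat\x_t/c_t-\vv_t\|\leq1/2$, the nearest $\e_j$ identifies $j_t$. By (\ref{range2}), Lemma \ref{simulation} applies, and so does Lemma \ref{game} for each value of the public coins. They bound the probability of this event by $1/6$ for $t>T/2$. Hence (\ref{far}) holds with probability at least $2/3$. It remains to choose $c_t$ and $\gamma_t$ so that $\x^*$ is the solution.

\paragraph{Squared hinge loss.}
Let $\theta=\min\{\frac12,\frac1{8T}\log\frac1\epsilon\}$, so that $\theta T\geq1$. Set
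\[
\lambda=\frac{\theta^2}2,\qquad c_t=(1-\theta)^t,\qquad y_t=\lambda\sum_{s=t}^Tc_s\leq\frac{\theta c_t}2,\qquad\gamma_t=c_{t-1}-c_t-y_t\geq\frac{\theta c_{t-1}}2.
\]
Let $a=\sqrt{n\mu/\lambda}$. Since $n\mu\leq1/16$ and $P\leq cP^*$, we have $a^2\leq1/2$. Taking $b_i-\A_i^T\x=a\,s_{t,j}(\x)$ gives $F=\frac{a^2}{2n}G$, where
\[
G(\x)=\lambda\|\x\|^2+\sum_{t,j}(s_{t,j}(\x))_+^2.
\]
By (\ref{values}) and $\alpha\leq\theta/4$, only the true records have positive loss at $\x^*$, and $s_{t,j_{t-1}}(\x^*)=y_t$. The gradient of $G$ in layer $t$ is $2(\lambda c_t-y_t+y_{t+1})\vv_t=\0$, where $y_{T+1}=0$. So $\x^*$ is optimal, and $G(\x^*)\leq\frac34\theta^2\sum_{t=1}^Tc_t^2\leq\theta$. Finally, $c_T^2\geq e^{-4\theta T}\geq\sqrt\epsilon$, so (\ref{far}) gives
\[
G(\hat\x)-G(\x^*)\geq\frac{\lambda Tc_T^2}{16}\geq\frac{\theta\sqrt\epsilon}{32}>\epsilon G(\x^*).
\]

\paragraph{Inequality constraints.}
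Let $\rho^2=128\epsilon/(\mu T)$, $c_t=\rho(2-t/T)$ and $\gamma_t=\rho/T$. Impose $s_{t,j}(\x)/\sqrt2\leq0$. By (\ref{values}), $\x^*$ is feasible and the true constraints are tight. The KKT conditions hold with multiplier $\sqrt2\mu\sum_{s=t}^Tc_s$ on the true constraint of layer $t$, and zero elsewhere. Hence $\|\uu^*\|\leq32T\sqrt{\mu\epsilon}\leq U$. Since $c_T=\rho$, (\ref{far}) gives (\ref{fourEps}), which contradicts (\ref{lag}).\hfill$\Box$

\section{Application to Least Squares and Linear Programming}

\subsection{Least Squares}

\begin{corollary}\label{cor_ls}
Let $\kappa\geq2$ and $0<\epsilon\leq10^{-4}$. Consider $\min_{\x}\|\A^T\x-\mathbf b\|^2$ with $\A\in\R^{d\times2d}$, where $\A\A^T$ has condition number at most $\kappa$. Suppose that an algorithm with $S$ bits makes $P$ passes of scans, and on every instance achieves $\|\hat\x-\x^*\|^2\leq\epsilon\|\x^*\|^2$ with probability above $1/3$. Then
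\[
P=\Omega\left(\min\left\{\sqrt\kappa\log\frac1\epsilon,\ (d^2/S)^{1/4}\right\}\right).
\]
\end{corollary}
\begin{proof}
Take the ridge instance of Section \ref{instances} with $n=d$ and $\mu=4/(d\kappa)$. Append the $d$ fixed records whose residuals are the coordinates of $\sqrt{d\mu}\,\x$. The resulting least squares problem has the same solution. The eigenvalues of its Gram matrix lie in $[d\mu,d\mu+2]$, so the condition number is at most $1+\kappa/2\leq\kappa$. The claim follows from the proof of Theorem \ref{thm1} and the second inequality in (\ref{ridgegap}).
\end{proof}

The Chebyshev iteration reaches this accuracy in $O(\sqrt\kappa\log\frac1\epsilon)$ passes while storing $O(d)$ numbers. With $O(d^2)$ numbers, one pass suffices to form the normal equations. For $\sqrt\kappa\log\frac1\epsilon\leq d^{\delta/4}$, no amount of memory up to $d^{2-\delta}$ bits saves more than a constant factor in the number of passes.

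\subsection{Linear Programming}

\begin{corollary}\label{cor_lp}
Fix an integer $p\geq1$, and let $d$ be large and $n=d^{3p+10}$. Consider feasible systems of $n$ linear inequalities in $\R^d$ with coefficients in $[-3,3]$. Suppose that an algorithm with $S\leq d^p$, using scans and draws, satisfies every inequality to within $1/d$ with probability above $1/3$ on every such system. Then $P=\Omega((d/\log d)^{1/3})$, with a constant depending on $p$.
\end{corollary}
\begin{proof}
Suppose $P\leq c(d/\log n)^{1/3}$. For large $d$, $P$ is then also at most $c$ times the last term of (\ref{range2}). Use the inequalities $s_{t,j}(\x)\leq0$ with $c_t=2-t/T$ and $\gamma_t=1/T$. Add the $2Tk$ fixed inequalities $\|\x_t\|_\infty\leq c_t/\sqrt k$. The point $\x^*$ is feasible.

If $\hat\x$ satisfies all inequalities to within $\zeta=1/d$, then $\|\hat\x_t\|\leq c_t+\zeta\sqrt k$. Summing along the true path gives $\ip{\vv_t}{\hat\x_t}\geq c_t-t\zeta$. Since $d\geq Tk$ and $\sqrt k\geq T\geq1000$,
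\[
\|\hat\x_t-c_t\vv_t\|^2\leq2c_t\zeta(\sqrt k+t)+\zeta^2k\leq c_t^2/4.
\]
So $\hat\x$ identifies $j_T$. By Lemmas \ref{game} and \ref{simulation}, this has probability at most $1/6$.
\end{proof}

\section{Conclusion}

We have shown that accelerated rates for ERM with linear predictors and for linearly constrained problems are forced by limited memory, even when the data are explicit and computation is free. With scans, this holds up to nearly quadratic memory. With scans and uniform draws, it holds for smooth losses and inequality constraints when the memory is a small power of $n$. Two questions remain open. The first is whether the term $(n^2/S)^{1/4}$ in Theorem \ref{thm1} can be raised to $n^2/S$. The second is whether the same lower bounds hold for algorithms that, like ARDCA, combine random draws with one stored variable per record.

\section*{Appendix A: Proof of Lemma \ref{svm}}

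The LAD instance has $m\leq2Tk\leq n/16$ nonzero records. They satisfy $b_i^2\leq\rho^2/(2k)\leq4096\epsilon/(n\mu)\leq1$. Replace each of them by the two data points $(\pm\A_i/2,\ 1/2\mp b_i/4)$, which have norm less than 1. With $n_0=\lfloor n/4\rfloor$, add $2n_0$ copies of $(\0,1/2)$ and $n_0$ copies of $(\0,-1/2)$. Fill the remaining positions with zero points, whose losses are constant.

Write $z=2(1+h)$ and $s_i=\frac12(\A_i^T\x-b_i(1+h))$. The two points from record $i$ have total loss
\[
(-h-s_i)_++(-h+s_i)_+\geq|s_i|-|h|\geq\tfrac12|\A_i^T\x-b_i|-\tfrac32|h|.
\]
The $3n_0$ added points have total loss $2n_0(-h)_++n_0(2+h)_+\geq n_0(2+|h|)$. Also $\frac\mu2z^2\geq2\mu-4\mu|h|$. All three bounds are equalities at $(\x^*,2)$. Together with (\ref{penalty}), they give
\[
F(\x,z)-F(\x^*,2)\geq\frac\mu2\|\x-\x^*\|^2+\left(\frac{n_0}n-\frac{3m}{2n}-4\mu\right)|h|.
\]
The last coefficient is at least $\frac15-\frac3{32}-4\mu$, which is positive for $\mu\leq1/40$.\hfill$\Box$

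\section*{Appendix B: Proof of Lemma \ref{simulation}}

We generate the draws in \emph{slots}. In each slot, every record receives an independent Poisson number of copies with mean $\tau$, and the copies are put in uniformly random order. The algorithm takes its draws from this list. The slot ends when the algorithm asks for a draw and none is left, when it scans the last record of a half, or when it finishes. Unused copies are discarded. Given its length, each list consists of independent uniform records. So the algorithm runs with the correct distribution.

We assign the slots to stages by a counter $r$, initially 1. When the scan finishes a half, we increase $r$ by 1. At the start of each slot, as long as the true record of layer $r$ has a positive count in that slot, we increase $r$ by 2. The slot is then run in stage $r$. We abort if $r$ exceeds $R$ or if more than $J$ slots are needed. The half being scanned always consists of the layers $t\not\equiv r$ and fixed records.

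The counts of the true records in a slot are independent of the permutations and of the past. The choice of $r$ inspects only counts in layers up to the final value of $r$. We may therefore take the counts of the true records in layers $t\leq r$ from public coins. The counts of all other records of the chain remain independent Poisson variables, and we take them from the batch.

The player of stage $r$ knows the true records of layers $t<r$, and the true record of layer $r$ has count zero. The player can generate the copies of the fixed records and the random order privately, and knows the half being scanned. So the player can run the slot. The message consists of the new state, the step number and the scan position, which takes $S+O(\log n)$ bits. Unused messages are blank. The seed is included in the public coins.

It remains to bound the probability of aborting. By Chebyshev's inequality, each of the first $J$ lists has at least $n\tau/2=n/(4T)$ entries, except with total probability at most $8TJ/n\leq1/24$. At most $2P$ slots end at the boundary of a half. If more than $J$ slots were needed, at least $6PT$ of these lists would be used up, which would take more than $Pn$ draws.

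The expected number of increases by 2 in one slot is at most $\sum_{l\geq1}(1-e^{-\tau})^l=e^\tau-1\leq1/T$. So the expected final value of $r$ is at most $1+2P+2J/T\leq19P$. By Markov's inequality, $r$ exceeds $R=500P$ with probability less than $1/24$. The simulation therefore aborts with probability at most $1/12$.\hfill$\Box$

\small
\begin{thebibliography}{99}

\bibitem{apcg} Q. Lin, Z. Lu, and L. Xiao. An accelerated randomized proximal coordinate gradient method and its application to regularized empirical risk minimization. \emph{SIAM J. on Optimization}, 25(4):2244--2273, 2015.

\bibitem{katyusha} Z. Allen-Zhu. Katyusha: The first direct acceleration of stochastic gradient methods. In \emph{STOC}, 2017.

\bibitem{lilin} H. Li and Z. Lin. On the complexity analysis of the primal solutions for the accelerated randomized dual coordinate ascent. arXiv:1807.00261, 2018.

\bibitem{nesterov} Yu. Nesterov. \emph{Introductory Lectures on Convex Optimization}. Springer, 2004.

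\bibitem{ws} B. Woodworth and N. Srebro. Tight complexity bounds for optimizing composite objectives. In \emph{NIPS}, 2016.

\bibitem{lan} G. Lan and Y. Zhou. An optimal randomized incremental gradient method. \emph{Mathematical Programming}, 171:167--215, 2018.

\bibitem{agarwal} N. Agarwal, S. Kakade, R. Kidambi, Y. T. Lee, P. Netrapalli, and A. Sidford. Leverage score sampling for faster accelerated regression and ERM. arXiv:1711.08426, 2017.

\bibitem{ds} M. Derezi\'nski and A. Sidford. Approaching optimality for solving dense linear systems with low-rank structure. arXiv:2507.11724, 2025.

\bibitem{leesidford} Y. T. Lee and A. Sidford. Efficient accelerated coordinate descent methods and faster algorithms for solving linear systems. In \emph{FOCS}, 2013.

\bibitem{as} Y. Arjevani and O. Shamir. Communication complexity of distributed convex learning and optimization. In \emph{NIPS}, 2015.

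\bibitem{bhsw} M. Braverman, E. Hazan, M. Simchowitz, and B. Woodworth. The gradient complexity of linear regression. In \emph{COLT}, 2020.

\bibitem{dem} M. Derezi\'nski, E. N. Epperly, and R. A. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.

\bibitem{kw} P. Kacham and D. P. Woodruff. Lower bounds on adaptive sensing for matrix recovery. arXiv:2311.17281, 2023.

\bibitem{mssv} A. Marsden, V. Sharan, A. Sidford, and G. Valiant. Efficient convex optimization requires superlinear memory. In \emph{COLT}, 2022.

\bibitem{cw} K. L. Clarkson and D. P. Woodruff. Numerical linear algebra in the streaming model. In \emph{STOC}, 2009.

\bibitem{dks} Y. Dagan, G. Kur, and O. Shamir. Space lower bounds for linear prediction in the streaming model. In \emph{COLT}, 2019.

\bibitem{ssv} V. Sharan, A. Sidford, and G. Valiant. Memory-sample tradeoffs for linear regression with small error. In \emph{STOC}, 2019.

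\bibitem{ckpssy} L. Chen, G. Kol, D. Paramonov, R. Saxena, Z. Song, and H. Yu. Almost optimal super-constant-pass streaming lower bounds for reachability. In \emph{STOC}, 2021.

\bibitem{ack} S. Assadi, Y. Chen, and S. Khanna. Polynomial pass lower bounds for graph streaming algorithms. In \emph{STOC}, 2019.

\bibitem{chanchen} T. M. Chan and E. Y. Chen. Multi-pass geometric algorithms. \emph{Discrete and Computational Geometry}, 37:79--102, 2007.

\bibitem{akz} S. Assadi, N. Karpov, and Q. Zhang. Distributed and streaming linear programming in low dimensions. In \emph{PODS}, 2019.

\bibitem{smooth} Yu. Nesterov. Smooth minimization of non-smooth functions. \emph{Mathematical Programming}, 103:127--152, 2005.

\bibitem{raz} R. Raz. Exponential separation of quantum and classical communication complexity. In \emph{STOC}, 1999.

\bibitem{kr} B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. In \emph{STOC}, 2011.

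\bibitem{nw} N. Nisan and A. Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. on Computing}, 22(1):211--219, 1993.

\bibitem{meckes} E. S. Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.

\bibitem{ov} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. of Functional Analysis}, 173:361--400, 2000.

\bibitem{kashin} B. S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 41:334--351, 1977.

\bibitem{rz} R. Raz and W. Zhan. The random-query model and the memory-bounded coupon collector. In \emph{ITCS}, 2020.

\bibitem{dinur} I. Dinur. Time-space lower bounds for bounded-error computation in the random-query model. In \emph{SODA}, 2024.

\bibitem{cll} E. Carlen, E. H. Lieb, and M. Loss. An inequality of Hadamard type for permanents. \emph{Methods and Applications of Analysis}, 13(1), 2006.

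\bibitem{nemirovski} A. Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{J. of Complexity}, 10(4):451--463, 1994.

\bibitem{cjjs} Y. Carmon, A. Jambulapati, Y. Jin, and A. Sidford. Thinking inside the ball: Near-optimal minimization of the maximal loss. In \emph{COLT}, 2021.

\end{thebibliography}
\end{document}
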